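\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\e}{\mathbf e}
\newcommand{\G}{\mathsf G}
\newcommand{\hw}{\widehat\varpi}
\DeclareMathOperator*{\Res}{Res}

\title{\bf Quantization of complex integrable systems:\\ topological recursion without spectral curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct the partition function of topological recursion from the underlying integrable system alone, and for integrable systems that come with no spectral curve. After a translation of its polarization, every projective Lagrangian fibration over an affine space has a formal twistor deformation, unique up to a scalar. Nothing is assumed about the singular fibres. The sections of the deformed polarization are discrete Fourier transforms of WKB series. For a principal polarization this defines free energies of all genera, which are unique when the system is weighted homogeneous. For families of spectral curves of any degree and genus whose generic singular member is nodal, we prove that the non-perturbative partition function of topological recursion is such a section. In particular, it is regular over every singular curve of the family.
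\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Partition functions and their Fourier transforms}

The topological recursion \cite{EO} assigns to a spectral curve $P(x,y)=0$ of genus $g$ a sequence of free energies $F_h$, and hence a partition function
\[
Z(\epsilon,\hbar)=\exp\sum_{h\ge0}\hbar^{2h-2}F_h(\epsilon).
\]
Here $\epsilon$ denotes the periods of $ydx$ over half of a symplectic basis of cycles. For the Weber curve $y^2=x^2/4-\epsilon$, the series $Z$ is essentially the asymptotic expansion of the Barnes function $G(1+\epsilon/\hbar)$. This example shows one defect of $Z$: its coefficients have poles where the curve becomes singular. In positive genus they also depend on the choice of cycles. Eynard and Mari\~no \cite{EM} removed the second defect by passing to the non-perturbative partition function
\begin{equation}\label{ZNP}
Z_{\rm NP}(\epsilon,\rho,\hbar)=\sum_{n\in\Z^g}e^{2\pi i\,n\cdot\rho}\,Z(\epsilon+\hbar n,\hbar).
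\end{equation}

Series of this shape also occur in gauge theory \cite{NO} and in the Kyiv formula for Painlev\'e tau functions \cite{GIL}. Iwaki \cite{Iw} proved that for a family of cubics \eqref{ZNP} is a formal tau function of Painlev\'e I. Eynard, Garcia-Failde, Marchal and Orantin \cite{EGMO} used the same transform to quantize spectral curves of any degree and genus, and its KP integrability was established in \cite{ABDKS}.

What kind of geometric object is $Z_{\rm NP}$? Section 9 of \cite{EGMO} asks for a description in terms of geometric quantization, in which a change of cycles is a change of polarization. It also asks whether the genericity conditions on the curve can be dropped. One may hope for an answer in which curves do not appear at all. The prepotential $F_0$ depends only on the integrable system formed by the Jacobians of the curves, and physicists expect the higher $F_h$ to exist for any Seiberg--Witten geometry. The recursion, however, needs a curve and a projection. The usual substitute is to solve the holomorphic anomaly equations with a gap condition on the discriminant \cite{BCOV,ABK,HK}. That method presupposes that the boundary conditions can be met, and it does not say what to impose at fibres which are not nodal.

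Several earlier ideas point towards an answer. Alexandrov, Persson and Pioline \cite{APP}, and Coman, Longhi and Teschner \cite{CLT}, regard series like \eqref{ZNP} as sections of a line bundle on a twistor space or on a moduli space of connections; see also \cite{Br}. Deformations of an integrable system over its smooth locus appear in the work of Arinkin \cite{Ar} and of Kontsevich and Soibelman \cite{KS}. Kaledin \cite{Ka} attached a twistor deformation to any line bundle on a symplectic resolution. His construction uses the vanishing of the higher cohomology of the structure sheaf, which fails for an integrable system.

\subsection{Main results}

The aim of this article is to \textbf{construct the partition function from the integrable system alone, and to prove that topological recursion computes it}.

Let $\pi:M\to B$ be a projective Lagrangian fibration with smooth total space, over an affine space or a convex domain, and let $L$ be a polarization. The system may depend on parameters. After a translation along the fibres, $L$ satisfies a condition that we call isotropy. In Theorem~\ref{thm:quant} we prove that the pair $(M,L)$ then has a twistor deformation $(\mathcal M,\cL)$ over $\C[[\hbar]]$. This deformation is unique, its only automorphisms are scalars, and every section of $L$ extends to it. The singular fibres are arbitrary. The obstruction groups do not vanish, but they form the de Rham complex of $B$, and the Poincar\'e lemma takes the place of a vanishing theorem.

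Near a smooth fibre, $\mathcal M$ has action-angle coordinates $(a,\rho)$. Theorem~\ref{thm:fourier} shows that, for a principal polarization, every section of $\cL$ takes the form
\[
\sum_{n\in\Z^g}e^{2\pi i\,n\cdot\rho}\,Z(a+\hbar n,\hbar)
\]
with $Z$ a WKB series. For other polarizations $Z$ is vector valued. We call a global deformation of the theta function a \emph{tau function}, and we \emph{define} the free energies as the coefficients of its $\log Z$.

The properties that are usually imposed on free energies now become theorems. A change of cycles acts on $Z$ by a Fourier transform (Theorem~\ref{thm:marking}). At a nodal fibre, $Z$ is the Barnes series times a regular series (Theorem~\ref{thm:gap}). The freedom in choosing a tau function is one holomorphic function on $B$ at each order, and a weighted homogeneous system has exactly one homogeneous tau function up to a constant (Theorem~\ref{thm:hom}).

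We then return to spectral curves. Theorem~\ref{thm:TR} states that, for a family of integral spectral curves whose generic singular member is nodal,
\[
Z_{\rm NP}\ \text{ is a tau function of the family of compactified Jacobians.}
\]
Thus the Fourier transform removes both defects of $Z$. The series \eqref{ZNP} is the local expansion of one section, which is regular over all the curves of the family, however singular. It follows that the free energies of a homogeneous family depend only on its integrable system (Corollary~\ref{cor:inv}).

Two ingredients of the last proof are known for curves. The behaviour of the $F_h$ under a change of cycles is taken from \cite{EO,EM}. Their gap at a node was recently proved by Chen, Chen, Fang and Zong \cite{CCFZ1,CCFZ2}; we include a short proof of the version that we need. As in \cite{EGMO}, all series in $\hbar$ are formal. We prove nothing about their summability, and we do not identify $\mathcal M$ with a moduli space of connections.

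\subsection{Organization of the article}

\begin{itemize}
\item Section~\ref{sec:sys} defines integrable systems and computes the cohomology that governs their deformations.
\item Section~\ref{sec:quant} defines quantizations and states the existence and uniqueness theorem.
\item Section~\ref{sec:fourier} describes the quantization near smooth and nodal fibres.
\item Section~\ref{sec:tau} constructs and characterizes tau functions.
\item Section~\ref{sec:TR} compares them with topological recursion.
\item Sections~\ref{sec:ex} and \ref{sec:concl} contain examples and open questions. The two longest proofs are in the appendices.
\end{itemize}

\subsection{General notations}

\begin{itemize}
\item We write $\e(z)=\exp(2\pi iz)$. The $B_{2h}$ are the Bernoulli numbers.
\item All spaces lie over a convex domain $T\subset\C^m$ of parameters $t$, which may be a point. Differential forms and the differential $d$ are relative to $T$. A \emph{constant} is a quantity that depends only on $t$ and $\hbar$.
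\item A \emph{box} is a manifold which, in some coordinates $(t,u)$, is the product of a convex domain of $T$ and a convex domain of $\C^g$. It is Stein and contractible, and closed forms on it are exact.
\item For $\pi:M\to B$ and $U\subset B$ we put $M_U=\pi^{-1}(U)$.
\item We write $da\wedge dv=\sum_i da_i\wedge dv_i$, with the Poisson bracket $\{a_i,v_j\}=\delta_{ij}$.
\end{itemize}

\section{Integrable systems}\label{sec:sys}

In this section we fix the class of systems to be quantized, and we identify the cohomology of their structure sheaf with the de Rham complex of the base.

\subsection{Definition and normal form}

\begin{definition}[Integrable system]
An \emph{integrable system} $(M,\varpi,L)$ over a box $B$ consists of the following.
\begin{itemize}
\item A complex manifold $M$, smooth over $T$, with a holomorphic symplectic form $\varpi$ on the fibres of $M\to T$.
\item A flat projective map $\pi:M\to B$ with connected fibres of dimension $g$, whose smooth fibres are Lagrangian.
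\item A line bundle $L$ on $M$ which is $\pi$-nef, and ample on the smooth fibres.
\end{itemize}
We denote by $B^0$ the set of regular values of $\pi$ and by $\Delta$ its complement. \hfill$\star$
\end{definition}

The smooth fibres are polarized abelian varieties. A \emph{marking} is a symplectic basis of their first homology over a small box $U\subset B^0$. Given a marking, there are coordinates $(t,a)$ on $U$ and a prepotential $F$, whose Hessian $\tau=F''(a)$ has positive imaginary part, such that
\begin{equation}\label{nf}
M_U=(U\times\C^g)\big/\big(v\sim v+\Pi m+\tau n,\quad m,n\in\Z^g\big),\qquad \varpi=da\wedge dv
\end{equation}
(see \cite{DM}). The diagonal integer matrix $\Pi$ is the type of the polarization. By the Appell--Humbert theorem, the sections of $L$ are the functions satisfying
\begin{equation}\label{nfL}
s(v+\Pi m+\tau n)=\e\Big(-n\cdot(v-\sigma)-\tfrac12n\cdot\tau n\Big)\,s(v)
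\end{equation}
for some vector $\sigma$ of functions on $U$. We identify $\sigma$ with the form $\sigma\cdot da$. Any Lagrangian section can serve as the origin $v=0$, so $\sigma$ can be changed by an arbitrary closed form.

We use two standard results on projective maps. The sheaves $R^p\pi_*K_M$ are torsion free \cite{Ko,Ta}, and $R^p\pi_*(K_M\otimes L)=0$ for $p>0$ when $L$ is $\pi$-nef and $\pi$-big \cite{Na}. Here $K_M$ is trivial. So the sheaves $R^p\pi_*\cO_M$ are torsion free, $H^1(M,L)=0$, and, by flatness, $\pi_*L$ is a vector bundle of rank $\det\Pi$.

\subsection{The de Rham complex of the base}

Cover $M$ by Stein open sets $V_i$ whose non-empty finite intersections are contractible, for instance by small convex balls. Write the transition functions of $L$ as $\e(\ell_{ij})$, so that $\nu_{ijk}=\ell_{ij}+\ell_{jk}-\ell_{ik}$ is an integer. On \v Cech cochains of $\cO_M$ define
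\[
(Dc)_{i_0\dots i_{p+1}}=\{\ell_{i_0i_1},c_{i_1\dots i_{p+1}}\}.
\]
This is the cup product with the cocycle of vector fields $\{\ell_{ij},\cdot\}$. It therefore acts on the sheaves $R^p\pi_*\cO_M$, independently of the choices.

\begin{lemma}\label{lem:dR}
There is an isomorphism of graded $\cO_B$-algebras $\phi:\Omega^\bullet_B\to R^\bullet\pi_*\cO_M$ with $\phi(dr)=Dr$ for $r\in\cO_B$, and it satisfies $D\phi=\phi\,d$.
\end{lemma}

The isomorphism is Matsushita's theorem \cite{Ma}. The splitting argument below is close to the one in \cite{Sch}.

\begin{proof}
Define $\phi$ on $1$-forms by contraction with $\{\ell_{ij},\cdot\}$, and extend it by cup product. In the normal form \eqref{nf}, the charts are related by lattice vectors $(m_{ij},n_{ij})$, and $\ell_{ij}$ is $-n_{ij}\cdot v$ plus a function on $U$. Hence $\phi(da_k)$ is the class of the integer cocycle $n^k=(n_{ij}^k)$, and $Dr=\sum_kn^k\,\partial r/\partial a_k$ for $r\in\cO(U)$. The classes $n^k$ form a basis of $H^1(\cO)$ on each fibre. So over $B^0$ the map $\phi$ is an isomorphism and $D\phi=\phi\,d$. The last identity then holds everywhere, since the sheaves are torsion free.

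Multiplication by $\varpi^g$, followed by integration along the fibres, gives a map ${\rm tr}:R^g\pi_*\cO_M\to\Omega^g_B$. By \eqref{nf}, ${\rm tr}\circ\phi$ is multiplication by a non-zero number over $B^0$, hence over $B$. It follows that $c\mapsto{\rm tr}(c\cup\phi(\cdot))$ is, up to a number, a left inverse of $\phi$ in each degree. The kernel of this left inverse is supported on $\Delta$, so it is zero.
\end{proof}

\begin{lemma}\label{lem:iso}
Let $o(L)$ be the $2$-form on $B$ such that $\phi(o(L))$ is the class of $\frac12\{\ell_{ij},\ell_{jk}\}$. In the normal form, $o(L)=d\sigma$. The form $o(L)$ is closed, and twisting $L$ by the topologically trivial bundle $\e(\phi(\beta))$, for a $1$-form $\beta$ on $B$, adds $d\beta$ to it.
\end{lemma}

\begin{proof}
Let $n=n_{ij}$ and $n'=n_{jk}$. For $\sigma=0$ one finds
\[
\{\ell_{ij},\ell_{jk}\}=-\tfrac12F'''(n,n,n')-\tfrac12F'''(n,n',n'),
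\]
which is the coboundary of $\frac16F'''(n,n,n)$. Adding $n_{ij}\cdot\sigma$ to $\ell_{ij}$ adds $\phi(d\sigma)$ to the class of $\frac12\{\ell_{ij},\ell_{jk}\}$. This proves the first claim. The other two hold over $B^0$, where the twist replaces $\sigma$ by $\sigma+\beta$, and so they hold over $B$.
\end{proof}

\begin{definition}[Isotropy]
The polarization $L$ is \emph{isotropic} if $o(L)=0$. \hfill$\star$
\end{definition}

By Lemma~\ref{lem:iso}, every $L$ becomes isotropic after a twist that only translates it on the smooth fibres. \emph{From now on $L$ is isotropic, and we choose the origin in \eqref{nfL} so that $\sigma=0$.}

\section{Quantization}\label{sec:quant}

We quantize by deforming the total space of $L$, minus its zero section, into a symplectic manifold on which $\hbar$ is the moment map for the action of $\C^*$. This is the notion of twistor deformation of \cite{Ka}, which we phrase in terms of charts.

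For $V\subset M$ open, let $V^\hbar$ be the formal manifold $V\times\C^*\times\operatorname{Spf}\C[[\hbar]]$. We write $\e(w)$ for the coordinate on $\C^*$ and put
\[
\hw=\varpi+d\hbar\wedge dw .
\]

\begin{definition}[Quantization]
A \emph{transition map} is an automorphism of $V^\hbar$ that fixes $t$ and $\hbar$, preserves $\hw$, commutes with $\C^*$, and has the form $(z,w)\mapsto(z,w+\ell(z))$ modulo $\hbar$.

A \emph{quantization} of $(M,\varpi,L)$ is a space $\cL^\times$ glued from charts $V_i^\hbar$ by transition maps, whose reductions $\e(\ell_{ij})$ are transition functions of $L$. An \emph{isomorphism} of quantizations is a map given in the charts by transition maps. \hfill$\star$
\end{definition}

The quotient $\mathcal M=\cL^\times/\C^*$ is a symplectic deformation of $M$, and it carries a line bundle $\cL$ deforming $L$. A section of $\cL$ is a function on $\cL^\times$ which has the form $s\,\e(-w)$ in each chart, with $s\in\cO[[\hbar]]$. Modulo $\hbar$, an isomorphism is the identity on $M$, but it may multiply $L$ by a non-constant function.

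\begin{theorem}[Canonical quantization]\label{thm:quant}
Let $(M,\varpi,L)$ be an integrable system over a box, with $L$ isotropic.
\begin{enumerate}
\item It has a quantization.
\item Any two quantizations are isomorphic.
\item Every automorphism of a quantization is the multiplication of $\cL$ by an invertible constant.
\item Every section of $L$ is the reduction modulo $\hbar$ of a section of $\cL$.
\end{enumerate}
\end{theorem}

\begin{proof}
See Appendix~\ref{app:A}.
\end{proof}

\begin{remark}
Constants act trivially on $\mathcal M$. So the local deformations $\mathcal M$ glue over any smooth base on which $o(L)=0$, for instance over $\mathbb P^g$.
\end{remark}

The theorem applies over every smaller box. We may therefore compute the global quantization locally by exhibiting any one model.

\section{Fourier expansions}\label{sec:fourier}

In this section we give such models near smooth fibres and near nodal fibres.

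\subsection{The standard model}

Fix a marking over $U\subset B^0$. For $n\in\C^g$ put
\[
Q_n(a)=\frac{F(a+\hbar n)-F(a)-\hbar\,n\cdot F'(a)}{\hbar^2}=\tfrac12n\cdot\tau n+O(\hbar).
\]
It satisfies
\begin{equation}\label{cocycle}
Q_{n+\nu}(a)=Q_n(a)+\nu\cdot\frac{F'(a+\hbar n)-F'(a)}\hbar+Q_\nu(a+\hbar n).
\end{equation}
Let $(m,n)\in\Z^{2g}$ act on $(U\times\C^g)^\hbar$ by
\begin{equation}\label{deck}
(a,v,w)\mapsto\Big(a+\hbar n,\ \ v+\Pi m+\frac{F'(a+\hbar n)-F'(a)}\hbar,\ \ w-n\cdot v-Q_n(a)\Big).
\end{equation}
In the \emph{action-angle coordinates}
\[
\rho=v-F'(a)/\hbar,\qquad W=w+F(a)/\hbar^2,
\]
we have $\hw=da\wedge d\rho+d\hbar\wedge dW$, and \eqref{deck} becomes
\begin{equation}\label{deck2}
(a,\rho,W)\mapsto(a+\hbar n,\ \rho+\Pi m,\ W-n\cdot\rho).
\end{equation}
So \eqref{deck} is a group action that preserves $\hw$. Modulo $\hbar$ it reduces to \eqref{nf} and \eqref{nfL}. The quotient is thus a quantization of $M_U$, which we call the \emph{standard model}. By Theorem~\ref{thm:quant}, any quantization is identified with it over $U$, uniquely up to a constant.

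\begin{theorem}[Fourier expansion]\label{thm:fourier}
The sections of $\cL$ over $M_U$ are exactly the series
\begin{equation}\label{fourier}
s(a,v)=\sum_{\nu\in\Pi^{-1}\Z^g}\e\big(\nu\cdot v+Q_\nu(a)\big)\,f_\nu(a+\hbar\nu),
\end{equation}
where $f_\nu\in\cO(U)[[\hbar]]$ depends only on $\nu$ modulo $\Z^g$. Equivalently, with $Z_\nu=\e(F/\hbar^2)f_\nu$,
\[
\e(F/\hbar^2)\,s=\sum_{\nu}\e(\nu\cdot\rho)\,Z_\nu(a+\hbar\nu).
\]
\end{theorem}

\begin{proof}
A section is periodic under $\Pi\Z^g$. Expanding it in a Fourier series gives \eqref{fourier}, with uniquely determined $f_\nu$. By \eqref{cocycle}, invariance under \eqref{deck} is equivalent to $f_{\nu+n}=f_\nu$ for all $n\in\Z^g$. Conversely, for such $f_\nu$, each coefficient of $\hbar$ in \eqref{fourier} is a sum of polynomials in $\nu$ against a decaying Gaussian, so it converges.
\end{proof}

\emph{From now on the polarization is principal}, so $\Pi=1$. A section then has a single \emph{Fourier coefficient} $f=f_0$, which is the average of $s$ over $v\in[0,1]^g$. As a function on $U$, it depends only on the marking, up to a constant factor. Indeed, the origin $v=0$ is determined by $L$, and the model does not see additive constants in $a$ or affine terms in $F$.

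\subsection{Change of marking}

The group $Sp(2g,\Z)$ is generated by the changes of marking in the next statement.

\begin{theorem}[Change of marking]\label{thm:marking}
Up to a constant factor, the Fourier coefficient of a section transforms as follows.
\begin{enumerate}
\item It is unchanged under $a\mapsto Aa$ with $A\in GL_g(\Z)$, and under $F\mapsto F+\frac12a\cdot Sa$ with $S$ an integer symmetric matrix.
\item Under the inversion $\tilde a=F'(a)$, $\tilde F=F-a\cdot F'(a)$, it becomes
\begin{equation}\label{gauss}
\tilde f=\int_{\mathbb R^g}\e\big(Q_\xi(a)\big)\,f(a+\hbar\xi)\,d\xi .
\end{equation}
\end{enumerate}
The integral is computed order by order in $\hbar$. It is the stationary phase expansion of the Fourier transform $\tilde Z(\tilde a)=\hbar^{-g}\int\e(-a\cdot\tilde a/\hbar^2)Z(a)\,da$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:quant} it suffices to exhibit one isomorphism between the two standard models. For $A$ it is the linear change of coordinates. For $S$ it is $v\mapsto v+\frac12\operatorname{diag}S$, because $n\cdot Sn\equiv n\cdot\operatorname{diag}S$ modulo $2$. Neither changes the average of $s$.

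For the inversion, put
\[
\tilde a=-\hbar\rho,\qquad\tilde\rho=a/\hbar,\qquad\tilde W=W+a\cdot\rho/\hbar .
\]
This preserves $\hw$. It carries the transformation \eqref{deck2} with indices $(m,n)$ to the one with indices $(n,-m)$. Define $a_*$ by $F'(a_*)=\tilde a$. In the regular coordinates the map reads
\[
a=a_*+\hbar\tilde v,\qquad v=\frac{F'(a_*+\hbar\tilde v)-F'(a_*)}\hbar,\qquad\tilde w=w+Q_{\tilde v}(a_*).
\]
Modulo $\hbar$ this is the classical relation $v=\tau\tilde v$, so the map is an isomorphism of quantizations. By \eqref{cocycle},
\[
\tilde s=\e\big(Q_{\tilde v}(a_*)\big)\,s=\sum_{n\in\Z^g}\e\big(Q_{\tilde v+n}(a_*)\big)\,f\big(a_*+\hbar(\tilde v+n)\big).
\]
Averaging over $\tilde v\in[0,1]^g$ gives \eqref{gauss}.
\end{proof}

This is the wave function property of \cite{ABK}, the integrated form of the holomorphic anomaly equations. It gives the description of a change of cycles asked for in \cite{EGMO}: one section of $\cL$ is expanded in two systems of action-angle coordinates.

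\subsection{Nodal fibres}

Write $a=(a_1,a')$ and $v=(v_1,v')$. Let $U$ be a box meeting $a_1=0$, and consider a prepotential
\[
F=F_s+F_r,\qquad 2\pi iF_s=\tfrac12a_1^2\log a_1-\tfrac34a_1^2,\qquad F_r\in\cO(U).
\]
With $\partial=\partial/\partial a_1$, define
\begin{equation}\label{barnes}
\begin{gathered}
\Lambda=\frac{2\pi i\,\partial^2}{(e^{\hbar\partial/2}-e^{-\hbar\partial/2})^2}\,F_s=\frac{2\pi iF_s}{\hbar^2}+\log\G,\\
\log\G=-\frac{\log a_1}{12}+\sum_{h\ge2}\frac{B_{2h}}{2h(2h-2)}\Big(\frac\hbar{a_1}\Big)^{2h-2}.
\end{gathered}
\end{equation}
Computing with the symbols of these operators gives
\begin{equation}\label{Lam}
\Lambda(a_1+\hbar)+\Lambda(a_1-\hbar)-2\Lambda(a_1)=\log a_1,\qquad
\frac{d}{d\hbar}\big(\Lambda(a_1+\hbar)-\Lambda(a_1)\big)=-\partial\Lambda(a_1).
\end{equation}

We now extend the standard model across $a_1=0$. Put $\rho^\circ=v_1-F_s'/\hbar$ and $W^\circ=w+F_s/\hbar^2$, and for $k\in\Z$ define
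\[
\psi_k=\e(k\rho^\circ)\exp\Lambda(a_1+k\hbar),\qquad
p_k=\frac{\psi_{k+1}}{\psi_k},\qquad q_k=\frac{\psi_{k-1}}{\psi_k},\qquad\e(w_k)=\frac{\e(W^\circ)}{\psi_k}.
\]
The negative powers of $\hbar$ cancel in $p_k$, $q_k$ and $w_k$. For example,
\[
p_k=\e(v_1)\,a_1^{k+1/2}+O(\hbar),\qquad \e(w_0)=\e(w)/\G .
\]
The first identity in \eqref{Lam} gives $p_kq_k=a_1+k\hbar$, and therefore
\begin{equation}\label{chain}
q_{k+1}=1/p_k,\qquad p_{k+1}=p_k(p_kq_k+\hbar),\qquad\e(w_{k+1})=\e(w_k)/p_k .
\end{equation}
The second identity gives, for $k=0$,
\[
\hw=\tfrac1{2\pi i}\,dq_k\wedge dp_k+da'\wedge dv'+d\hbar\wedge dw_k .
\]
The right side is invariant under \eqref{chain}, so the formula holds for all $k$. We let $p_k$ and $q_k$ take the value zero, and we glue the resulting charts by \eqref{chain}.

The action \eqref{deck} extends to the glued space. The element $m$ only translates $v'$. The element $n$ acts in two steps. Put $h=(F_r(a+\hbar n)-F_r(a))/\hbar$. The first step adds $(\partial h,\partial_{a'}h,\partial_\hbar h)$ to $(\rho^\circ,v',W^\circ)$. In chart $k$ it multiplies $p_k$ and $q_k$ by $\e(\partial h)$ and $\e(-\partial h)$, and it adds $\partial_\hbar h-k\,\partial h$ to $w_k$. The second step is
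\[
(a,W^\circ)\mapsto(a+\hbar n,\ W^\circ-n_1\rho^\circ-n'\cdot v').
\]
It sends chart $k$ to chart $k-n_1$, keeps the values of $p$ and $q$, and subtracts $n'\cdot v'$ from the coordinate $w_k$. Both steps are holomorphic at $a_1=0$.

Modulo $\hbar$, the quotient is Mumford's degeneration of torus rank one with period matrix $F''$, together with its theta bundle \cite{Mu}.

\begin{definition}[Nodal point]
A point of $\Delta$ is \emph{nodal} if, over a box around it, $(M,\varpi,L)$ is isomorphic to this quotient modulo $\hbar$, for some $F_r$. The corresponding marking is called \emph{adapted}. The system is \emph{nodal in codimension one} if all points of $\Delta$ are nodal, outside an analytic subset of codimension two in $B$. \hfill$\star$
\end{definition}

\begin{theorem}[Gap]\label{thm:gap}
Let $s$ be a section of $\cL$ near a nodal point, and let $f$ be its Fourier coefficient in an adapted marking. Then $f/\G\in\cO(U)[[\hbar]]$. If $s$ generates $\pi_*L$ modulo $\hbar$, then $f/\G$ is invertible.
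\end{theorem}

\begin{proof}
By Theorem~\ref{thm:quant} we may use the quantization just constructed. In chart $0$ the section is the holomorphic series $s/\G$. Real translations of $v$ rotate $p_0$ and $q_0$ in opposite directions and translate $v'$. The average $f/\G$ is therefore a holomorphic function of $t$, $a'$ and $p_0q_0=a_1$.

Riemann's theta series is
\[
\sum_{n\in\Z^g}p_0^{n_1}(p_0q_0)^{n_1(n_1-1)/2}\,\e\big(n'\cdot v'+\tfrac12n\cdot F_r''\,n\big).
\]
It is a holomorphic section of $L$ with average $1$. It is a holomorphic multiple of any generator of $\pi_*L$, so the average of a generator does not vanish.
\end{proof}

\section{Tau functions}\label{sec:tau}

We now single out the global sections that deform the theta function. The line bundle $\pi_*L$ is trivial, because $B$ is a box.

\begin{definition}[Tau function]
A \emph{tau function} is a global section $\cT$ of $\cL$ whose reduction modulo $\hbar$ generates $\pi_*L$. Its Fourier coefficients $f$ are invertible. Its \emph{partition function} and its \emph{free energies} in a given marking are defined by
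\[
Z=\e(F/\hbar^2)\,f,\qquad\log f=\sum_{h\in\{1,\frac32,2,\dots\}}\hbar^{2h-2}F_h .
\]
The free energies are defined up to additive constants. \hfill$\star$
\end{definition}

\begin{lemma}[Holomorphic ambiguity]\label{lem:amb}
Tau functions exist. Let $\cT$ be one, with Fourier coefficients $f$.
\begin{enumerate}
\item Given $j\ge0$ and $r\in\cO(B)$, there is a tau function $\cT'\equiv\cT$ modulo $\hbar^j$ with $\log(f'/f)=\hbar^jr+O(\hbar^{j+1})$ in every marking.
\item If a tau function $\cT'$ is not a constant multiple of $\cT$, there are $j\ge0$ and a non-constant $r\in\cO(B)$ with $d\log(f'/f)=\hbar^jdr+O(\hbar^{j+1})$ in every marking.
\end{enumerate}
\end{lemma}

\begin{proof}
Existence follows from part 4 of Theorem~\ref{thm:quant}. Let $\theta$ be the reduction of $\cT$, so that $H^0(M,L)=\cO(B)\theta$. The map $s\mapsto f$ is linear over constants, and it is linear over $\cO(B)$ modulo $\hbar$. For part 1, take a lift of $e^r\theta$ if $j=0$, and otherwise add to $\cT$ a lift of $r\theta$ multiplied by $\hbar^j$. For part 2, the first non-zero coefficient of $\cT'-\cT$ is a section of $L$. As long as it is a constant multiple of $\theta$, absorb it by rescaling $\cT'$. This process stops, since $\cT'$ is not a constant multiple of $\cT$.
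\end{proof}

\subsection{Homogeneous systems}

We call the system \emph{homogeneous of weight} $k>0$ if $B=\C^m\times\C^g$ and $\C^*$ acts on $M$, covering a diagonal action on $B$ with positive weights, so that $\lambda^*\varpi=\lambda^k\varpi$ and $\lambda^*L\cong L$. A tau function is \emph{homogeneous} if each $dF_h$ has weight $(2-2h)k$.

\begin{theorem}[Canonical free energies]\label{thm:hom}
A homogeneous, principally polarized integrable system has a homogeneous tau function, and it is unique up to a constant factor.
\end{theorem}

\begin{proof}
The map $(z,w,\hbar)\mapsto(\lambda z,w,\lambda^k\hbar)$ multiplies $\hw$ by $\lambda^k$, so it pulls back a quantization to a quantization. By Theorem~\ref{thm:quant} it induces an operator $S_\lambda$ on sections, defined up to a constant. It also pulls back standard models to standard models. Hence $S_\lambda$ replaces $f(b,\hbar)$ by $f(\lambda b,\lambda^k\hbar)$, and $\cT$ is homogeneous exactly when every $S_\lambda\cT$ is proportional to $\cT$.

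Fix $\lambda=\frac12$. Suppose that $S_\lambda\cT$ and $\cT$ first differ at order $j$, by the function $r$ of Lemma~\ref{lem:amb}. We may assume $r(0)=0$. Then the series
\[
\psi=\sum_{i\ge0}(\lambda^{jk}\lambda^*)^ir
\]
converges on $B$. Changing $\cT$ by $\psi$ at order $j$ replaces $r$ by $r+\lambda^{jk}\lambda^*\psi-\psi=0$. By induction we obtain a tau function with $S_\lambda\cT$ proportional to $\cT$.

If two such tau functions first differed by $r$ at order $j$, we would have $\lambda^{jk}\lambda^*dr=dr$. Iterating this gives $dr=0$. So $\cT$ is unique up to a constant. Finally, each $S_\mu\cT$ has the same property as $\cT$, and is therefore proportional to it.
\end{proof}

\subsection{Systems that are nodal in codimension one}

\begin{theorem}[Characterization]\label{thm:char}
Assume that the system is nodal in codimension one. Suppose that for each marking over each small box in $B^0$ we are given an invertible series $f^*$, up to a constant factor and compatibly with restriction. These series are the Fourier coefficients of a tau function if and only if
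\begin{enumerate}
\item they transform according to Theorem~\ref{thm:marking}, and
\item in an adapted marking, every coefficient of $d\log(f^*/\G)$ is holomorphic at the nodal points, outside a subset of codimension two in $B$.
\end{enumerate}
\end{theorem}

\begin{proof}
The conditions are necessary by Theorems~\ref{thm:marking} and \ref{thm:gap}. Conversely, let $\cT$ be a tau function such that $d\log(f^*/f)=O(\hbar^j)$ in all markings. For $j=0$ any tau function will do. Let $\alpha$ be the coefficient of $\hbar^j$.

Multiplying $f$ by $\exp(\hbar^jr)$ multiplies the integral \eqref{gauss} by $\exp(\hbar^jr+O(\hbar^{j+1}))$. So $\alpha$ does not depend on the marking, and it is a closed holomorphic form on $B^0$. By condition 2 and Theorem~\ref{thm:gap}, it extends across $\Delta$ outside codimension two. By Hartogs' theorem it extends to $B$. Hence $\alpha=dr$ with $r\in\cO(B)$. Part 1 of Lemma~\ref{lem:amb} gives a tau function, congruent to $\cT$ modulo $\hbar^j$, for which the agreement holds to one more order. These tau functions converge $\hbar$-adically.
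\end{proof}

Both conditions are invariant under $\hbar\mapsto-\hbar$. So if the system is also homogeneous, the homogeneous tau function has constant $F_h$ for all half-integers $h$.

\section{Topological recursion}\label{sec:TR}

In this section we show that, for spectral curves, the free energies of Section~\ref{sec:tau} are those of topological recursion.

\subsection{Spectral families}

Let $B=T\times\C^g$, and let $\mathcal P\subset\mathbb P^1$ be a finite set containing $\infty$. Let $P_b(x,y)=y^d+\cdots$ be a polynomial in $y$ whose coefficients are rational in $x$, with poles in $\mathcal P$, and holomorphic in $b=(t,u)$. Let $C_b$ be the curve $P_b=0$ over $\mathbb P^1\setminus\mathcal P$, completed by smooth points over $\mathcal P$. By ramification points we mean those of $x$ that do not lie over $\mathcal P$.

\begin{definition}[Spectral family]\label{def:fam}
The curves $C_b$ form a \emph{spectral family} if the following hold.
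\begin{enumerate}
\item They form a flat family of integral curves of arithmetic genus $g$. The points over $\mathcal P$ form disjoint sections, along which $x$ has constant ramification index.
\item For every $b$, the variations $-\partial_{u_i}P_b\,dx/\partial_yP_b$ of $ydx$ form a basis of $H^0(C_b,K_{C_b})$.
\item The generic $C_b$ is smooth, and its ramification points are simple, with distinct critical values. Outside a subset of codimension two in $B$, every singular $C_b$ has just one singular point, which is a node with no vertical branch, and its ramification points are simple. \hfill$\star$
\end{enumerate}
\end{definition}

In the language of \cite{EGMO}, $t$ stands for the spectral times and $u$ for the remaining moduli. The singularities that occur in codimension two are unrestricted.

Given cycles $(\mathcal A_i,\mathcal B_i)$ on a smooth $C_b$, put $a_i=\epsilon_i=\frac1{2\pi i}\oint_{\mathcal A_i}ydx$. By condition 2 these are local coordinates, and $\partial_{\epsilon_i}(ydx)=2\pi i\,\eta_i$, where the $\eta_i$ are the normalized holomorphic differentials. The prepotential is defined by $\partial_{\epsilon_i}F=\frac1{2\pi i}\oint_{\mathcal B_i}ydx$, and $F''$ is the period matrix.

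\begin{proposition}\label{prop:jac}
Let $M\to B$ be the family of compactified Jacobians of degree $g-1$, and let $L=\cO(\Theta)$. Then $M$ is an integrable system with prepotential $F$. It is nodal in codimension one, and $L$ is principal and isotropic.
\end{proposition}

\begin{proof}
The curves are integral with planar singularities. So $M\to B$ is flat and projective, with integral fibres of dimension $g$ \cite{AIK,AK}, and $\Theta$ is a relatively ample divisor \cite{So}.

By \cite[Sections B and C]{FGS}, a family of compactified Jacobians has smooth total space if the first-order deformations of the local equations of $C_b$ span $\cO_{C_b}/\mathfrak c$, where $\mathfrak c$ is the conductor. Let $\nu:\tilde C\to C_b$ be the normalization. Multiplication by $dx/\partial_yP_b$ identifies $\cO_{C_b}/\mathfrak c$ with $K_{C_b}/\nu_*K_{\tilde C}$. The space $H^0(K_{C_b})$ surjects onto this quotient, because $H^1(K_{\tilde C})\to H^1(K_{C_b})$ is an isomorphism for an integral curve. By condition 2, $M$ is smooth over $T$.

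Over a smooth curve, Riemann's theorem identifies $(M,\Theta)$ with \eqref{nf} and \eqref{nfL}, for $\Pi=1$ and $\sigma=0$. Set $\varpi=da\wedge dv$. This form does not depend on the cycles: it is induced by the duality between $H^1(\cO_{C_b})$ and $H^0(K_{C_b})$, and the possible origins differ by half-periods, which are closed forms.

Near a nodal curve let $\mathcal A_1$ be the vanishing cycle. The $\epsilon_i$ are still coordinates, by condition 2, and $\epsilon_1$ is a unit times the smoothing parameter of the node. The matrix $F''-F_s''$ is holomorphic \cite[Chapter III]{Fay}. So $F=F_s+F_r$ up to affine terms, with $F_r$ holomorphic. The compactified Jacobian with its theta divisor is Mumford's degeneration for this period matrix \cite{Mu,Al}. Thus $\varpi$ extends as a symplectic form, and the point is nodal.

What remains has codimension two in $M$, by flatness. The form $\varpi$ extends across it by Hartogs' theorem. It stays non-degenerate, because the zeros of $\varpi^g$ would form a divisor.
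\end{proof}

\subsection{The non-perturbative partition function}

Let $\omega_{h,n}$ be the differentials of topological recursion, with the conventions of \cite[Section 3]{EGMO}. Thus $\omega_{0,1}=ydx$, and $\omega_{0,2}$ is the Bergman kernel normalized on the cycles $\mathcal A_i$. We write $F_h^{\rm TR}=\omega_{h,0}$. Up to affine terms, $F_0^{\rm TR}=2\pi iF$. We use the following results of \cite{EO}.

\begin{itemize}
\item For $n\ge1$ and $2h-2+n>0$, the differential $\omega_{h,n}$ has poles only at the ramification points. It has no residues and no $\mathcal A$-periods.
\item One has
\begin{equation}\label{var}
\partial_{\epsilon_i}F_h^{\rm TR}=\oint_{\mathcal B_i}\omega_{h,1},\qquad
(2-2h)F_h^{\rm TR}=\sum_p\Res_p\Phi\,\omega_{h,1}\quad(h\ge2),
\end{equation}
where $d\Phi=ydx$ and $p$ runs over the ramification points.
\item For $h\ge1$, $F_h^{\rm TR}$ depends only on the span of the $\mathcal A_i$. Under the inversion of the marking, $F_1^{\rm TR}$ changes by $-\frac12\log\det\tau$, up to a constant. For $h\ge2$, $F^{\rm TR}_h$ becomes the sum over connected stable graphs of genus $h$, with vertices $\partial_\epsilon^nF^{\rm TR}_{h'}$ and propagator $-\tau^{-1}/2\pi i$ (see \cite[Sections 3.1 and 3.3]{EM}).
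\end{itemize}

\begin{proposition}\label{prop:TRgap}
Let $h\ge1$. The form $dF_h^{\rm TR}$ is holomorphic wherever $C_b$ is smooth. Near a nodal curve as in Definition~\ref{def:fam}, with vanishing cycle $\mathcal A_1$, the form
\[
dF_h^{\rm TR}+\frac{B_{2h}}{2h}\,\epsilon_1^{1-2h}\,d\epsilon_1
\]
is holomorphic.
\end{proposition}

\begin{proof}
See Appendix~\ref{app:B}.
\end{proof}

\begin{theorem}[Topological recursion computes a tau function]\label{thm:TR}
For every spectral family there is a tau function $\cT$ of its compactified Jacobians with the following property. In every marking, its partition function is $\exp\sum_{h\ge0}\hbar^{2h-2}F_h^{\rm TR}$, up to a factor depending only on $t$ and $\hbar$. Hence $Z_{\rm NP}$ is the expansion in action-angle coordinates of a section of $\cL$ which is regular on the whole of $M$.
\end{theorem}

\begin{proof}
Put $f^*=\exp\sum_{h\ge1}\hbar^{2h-2}F_h^{\rm TR}$. By Proposition~\ref{prop:TRgap}, this is defined up to a constant near every point of $B^0$. The Gaussian $\e(\frac12\xi\cdot\tau\xi)$ has mass $\det(\tau/i)^{-1/2}$ and covariance $-\tau^{-1}/2\pi i$. So, by Wick's theorem, the rule recalled above is exactly \eqref{gauss}. This is condition 1 of Theorem~\ref{thm:char}. By \eqref{barnes},
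\[
d\log\G=-\sum_{h\ge1}\hbar^{2h-2}\frac{B_{2h}}{2h}\,a_1^{1-2h}\,da_1,
\]
so Proposition~\ref{prop:TRgap} gives condition 2. Theorem~\ref{thm:char} provides $\cT$. Its expansion is \eqref{ZNP}, by Theorem~\ref{thm:fourier}.
\end{proof}

Call a spectral family homogeneous if it is preserved by a rescaling of $x$ and $y$ under which $ydx$ and all coordinates of $B=\C^m\times\C^g$ have positive weight. If $ydx$ has weight $k$, then $dF_h^{\rm TR}$ has weight $(2-2h)k$. Theorem~\ref{thm:hom} and Lemma~\ref{lem:amb} give the following.

\begin{corollary}[Invariance]\label{cor:inv}
The free energies of a homogeneous spectral family are the canonical free energies of its integrable system. If two spectral families have isomorphic integrable systems, the first non-constant difference $F_h^{\rm TR}-\tilde F_h^{\rm TR}$, if there is one, extends to a holomorphic function on $B$. If both are homogeneous and the isomorphism is equivariant, then $dF_h^{\rm TR}=d\tilde F_h^{\rm TR}$ for all $h\ge1$.
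\end{corollary}

The isomorphism in this statement need not come from a map between the curves.

\section{Examples}\label{sec:ex}

\subsection{Curves of Painlev\'e I type}

Take $y^2=x^{2g+1}+\sum_{j\le2g}c_jx^j$, with $u=(c_0,\dots,c_{g-1})$ and with the other coefficients as parameters. Outside codimension two, the polynomial has at most one double root and no other multiple root. So this is a spectral family. It is homogeneous, with weights $2$ and $2g+1$ for $x$ and $y$. Its $Z_{\rm NP}$ is therefore the unique homogeneous tau function, and it is regular even over the curve $y^2=x^{2g+1}$. For $g=1$, after a rescaling, we recover the series of \cite{Iw}, now characterized by the elliptic fibration alone.

\subsection{Plane curves of any degree}

Let $P$ be a polynomial of total degree $d\ge3$, monic in $y$. Let $u$ be the coefficients of the monomials of degree at most $d-3$, and let the other coefficients $t$ vary in a small polydisc. Assume that the curves have $d$ distinct points at infinity, and that no non-empty proper subset of the residues of $ydx$ at these points sums to zero.

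The residue theorem shows that all the curves are integral. Condition 2 is the adjunction formula. Condition 3 holds because the discriminant of plane curves is irreducible, its general member has one node, and a general projection is simply ramified and is tangent to neither branch. So Theorem~\ref{thm:TR} applies in every degree. The case $d=3$ is the family of cubics treated in \cite[Section 8.2]{EGMO}.

\subsection{The first free energy}

Consider a homogeneous system that is nodal in codimension one. Let $\delta$ be a reduced homogeneous equation of the divisorial part of $\Delta$. The function $\delta^{-1/12}\det(\partial a/\partial u)^{-1/2}$ satisfies both conditions of Theorem~\ref{thm:char} modulo $\hbar$, and its logarithmic differential has weight zero. The first step in the proofs of Theorems~\ref{thm:char} and \ref{thm:hom} then gives
\[
F_1=-\frac12\log\det\frac{\partial a}{\partial u}-\frac1{12}\log\delta,
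\]
up to a constant. This is the formula used in gauge theory \cite{HK}.

\subsection{Fibres that are not Jacobians}

The intermediate Jacobians of the hyperplane sections of a general cubic fourfold compactify to a Lagrangian fibration over $\mathbb P^5$ \cite{LSV}. Its smooth fibres are not Jacobians of curves. Theorems~\ref{thm:quant} and \ref{thm:fourier} apply over each affine chart, for any ample line bundle. They also apply to Hitchin systems with smooth total space, over the whole Hitchin base, including the nilpotent cone.

\section{Conclusion and outlooks}\label{sec:concl}

The non-perturbative partition function is the theta function of a canonical deformation of the integrable system. The poles of the $F_h$, and their dependence on the cycles, both come from the action-angle coordinates in which this theta function is expanded. Spectral curves provide one way of computing it, but they are not needed to define it.

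Three questions remain. For spectral curves we expect $\mathcal M$ to be the moduli space of the quantum curves of \cite{EGMO}, with $\cL$ its determinant line bundle. One would also like to know when $\mathcal M$ and $\cT$ converge, so that the divergence of $Z$ is due to the coordinates alone. Finally, a non-commutative deformation of $\cL^\times$ should give the refined free energies of an arbitrary integrable system.

\appendix

\section{Proof of Theorem~\ref{thm:quant}}\label{app:A}

\subsection{Transition maps}

For $h\in\hbar\,\cO(V)[[\hbar]]$ let $X_h=\{h,\cdot\}+(\partial_\hbar h)\,\partial_w$. This is the Hamiltonian vector field of $h$, so $\iota_{X_h}\hw=-dh$. Its exponential is a transition map, and it adds $\ell$ to $w$ modulo $\hbar$ if $h=\hbar\ell+O(\hbar^2)$. Let $\mathcal G$ be the sheaf of groups of symbols $\exp h$, multiplied by the Campbell--Hausdorff formula for the Poisson bracket.

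\begin{lemma}
If $V$ is simply connected, $\exp h\mapsto\exp X_h$ maps $\mathcal G(V)$ onto the group of transition maps, acting on functions. Its kernel is $\exp(\hbar\Z)$.
\end{lemma}

\begin{proof}
After composing with some $\exp X_{\hbar\ell}$, a transition map becomes the identity modulo $\hbar$. It is then the exponential of a vector field $Y=Y_V+Y_w\partial_w$, which vanishes modulo $\hbar$, does not depend on $w$, and preserves $\hw$. So the form $\iota_Y\hw=\iota_{Y_V}\varpi-Y_w\,d\hbar$ is closed, and it vanishes at $\hbar=0$. It therefore equals $-dh$, with $h=\int_0^\hbar Y_w\,d\hbar$.

If $\exp X_h$ is trivial on the coordinates of $V$, then $h$ is constant. It then adds $\partial_\hbar h$ to $w$, and so it is trivial exactly when $h\in\hbar\Z$.
\end{proof}

We use \v Cech cochains with increasing indices. By the lemma, a quantization in the cover $\{V_i\}$ is a cochain $G_{ij}=\exp(\hbar\ell_{ij}+O(\hbar^2))$ whose \emph{defect}
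\[
E_{ijk}=\log\big(G_{ij}G_{jk}G_{ik}^{-1}\big)-\hbar\,\nu_{ijk}
\]
vanishes. Two quantizations can be written in a common cover with the same $\ell_{ij}$. Note that $\hbar\nu_{ijk}$ is central, and that
\[
\operatorname{Ad}_{G_{ij}}c=c+\hbar\{\ell_{ij},c\}+O(\hbar^2)\quad\text{for }c\in\cO .
\]
Since $B$ is Stein, Lemma~\ref{lem:dR} identifies $(H^\bullet(M,\cO_M),D)$ with the de Rham complex of the box $B$. So $D$ is exact in positive degrees, and its kernel in degree zero consists of the constants.

\subsection{Existence}

Start with $G_{ij}=\exp(\hbar\ell_{ij})$. Its defect is $\frac{\hbar^2}2\{\ell_{ij},\ell_{jk}\}+O(\hbar^3)$. By isotropy the leading term is a coboundary, so a correction of order $\hbar^2$ makes the defect $O(\hbar^3)$.

Suppose that $E=\hbar^mc+\hbar^{m+1}c'+\cdots$ with $m\ge3$. The elements $K_{ijk}=G_{ij}G_{jk}G_{ik}^{-1}$ satisfy
\[
K_{ijk}K_{ikl}=\big(G_{ij}K_{jkl}G_{ij}^{-1}\big)K_{ijl}.
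\]
Modulo $\hbar^{m+2}$ they commute with each other, and this identity gives
\[
\delta c=0,\qquad\delta c'+Dc=0,
\]
where $\delta$ is the \v Cech differential. So the class of $c$ is killed by $D$. By exactness there are a $1$-cocycle $\beta$ and a $1$-cochain $\beta'$ with $c+D\beta+\delta\beta'=0$.

Replace $G_{ij}$ by $\exp(b_{ij})G_{ij}$, where $b=\hbar^{m-1}\beta+\hbar^m\beta'$. This replaces $K_{ijk}$ by
\begin{equation}\label{modif}
\exp(b_{ij})\,\exp(\operatorname{Ad}_{G_{ij}}b_{jk})\,K_{ijk}\,\exp(-b_{ik}).
\end{equation}
The brackets of the $b$'s are $O(\hbar^{2m-2})$, and $2m-2\ge m+1$. So the new defect is
\[
\hbar^m(c+D\beta+\delta\beta')+O(\hbar^{m+1})=O(\hbar^{m+1}).
\]
This step changes $G$ only from order $m-1\ge2$ on. The process therefore converges to a quantization.

\subsection{Uniqueness}

Let $G$ and $G'$ be two quantizations. Write $G'_{ij}=\exp(b_{ij})G_{ij}$, where $b=\hbar^m\beta+\hbar^{m+1}\beta'+\cdots$ and $m\ge2$. Both defects vanish, so \eqref{modif} modulo $\hbar^{m+2}$ gives
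\[
\delta\beta=0,\qquad\delta\beta'+D\beta=0 .
\]
By exactness, $\beta_{ij}=\{\ell_{ij},r\}+r_j-r_i$ for some $r\in\cO(B)$ and $r_i\in\cO(V_i)$. Put $h_i=\hbar^{m-1}r+\hbar^mr_i$. Then
\[
\exp(-h_i)\,G_{ij}\exp(h_j)=\exp(-h_i)\exp(\operatorname{Ad}_{G_{ij}}h_j)\,G_{ij}=\exp\big(\hbar^m\beta_{ij}+O(\hbar^{m+1})\big)\,G_{ij}.
\]
So $G$ is isomorphic to a quantization that agrees with $G'$ modulo $\hbar^{m+1}$. The composition of these isomorphisms converges.

\subsection{Automorphisms and sections}

An automorphism is given by elements $\exp h_i$. Modulo $\hbar$ it multiplies $L$ by $\e(r)$ for some $r\in\cO(B)$, and we normalize the $h_i$ by $h_i=\hbar r+O(\hbar^2)$. The compatibility condition is then $h_i=\operatorname{Ad}_{G_{ij}}h_j$. The first non-zero coefficient of $h$ is thus a global function, and the next order shows that $D$ kills its class. So it is a constant. Subtracting it and repeating, we find that $h$ is a constant. The automorphism then adds the constant $\partial_\hbar h$ to $w$.

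Finally, the obstruction to lifting a section of $\cL$ from one order in $\hbar$ to the next lies in $H^1(M,L)$, which vanishes. \qed

\section{Proof of Proposition~\ref{prop:TRgap}}\label{app:B}

We write $F_h$ for $F_h^{\rm TR}$. Fix $b_0$ such that $C_{b_0}$ is smooth, or nodal as in Definition~\ref{def:fam}. Let $\mathcal D\subset\mathbb P^1\setminus\mathcal P$ be a union of small disjoint discs centred at the zeros of the discriminant of $P_{b_0}$, and put $N=x^{-1}(\mathcal D)\subset C_b$.

For $b$ near $b_0$ with $C_b$ smooth, $N$ contains all the ramification points. It is a union of discs and, in the nodal case, one annulus. We use $x$ to identify the points outside $N$ for different $b$. We draw all the cycles outside $\overline N$, except that in the nodal case $\mathcal B_1$ crosses the annulus once. In that case $\mathcal A_1$ runs parallel to a boundary circle of the annulus.

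\medskip\noindent{\bf Step 1: Holomorphy outside $N$.}
We claim that, for $n\ge1$ and $2h-2+n>0$, the differential $\omega_{h,n}$ is holomorphic in $b$ near $b_0$ as long as its arguments stay outside $\overline N$. For smooth $C_{b_0}$, compare \cite{BBCKS}.

For $z$ in a component of $\overline N$, let $H(z_0,z)=\int_o^z\omega_{0,2}(z_0,\cdot)$, where $o$ is a boundary point of that component and the path stays in it. This is single valued, because $\omega_{0,2}$ has no $\mathcal A_1$-period. In $z_0$ it is the $\mathcal A$-normalized differential of the third kind with poles at $z$ and $o$. Such differentials exist uniquely on $C_{b_0}$ as well, as sections of its dualizing sheaf, and they depend holomorphically on $b$. Hence $H$ is holomorphic in $b$ for $z\in\partial N$, and so is $\omega_{0,2}$ away from the node.

We now use the loop equations \cite{BE}, \cite[Theorem 4.1]{EGMO}. Let $b$ be generic, let $2h-1+n>0$, and let $\mathbf z=(z_1,\dots,z_n)$ lie outside $\overline N$. Put
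\[
\mathcal Q(\lambda,y)=\sum_{l=1}^d\frac{(-1)^ly^{d-l}}{d\lambda^l}\sum_{\substack{\beta\subset x^{-1}(\lambda)\\|\beta|=l}}\ \sum\ \prod_i\omega_{h_i,|\mu_i|+|J_i|}(\mu_i,J_i).
\]
The inner sum runs over the partitions of $\beta$ into non-empty blocks $\mu_1,\dots,\mu_k$, the decompositions $\mathbf z=J_1\sqcup\dots\sqcup J_k$, and the genera with $\sum h_i=h+k-l$. The loop equations state that $\mathcal Q$ is holomorphic for $\lambda\in\mathcal D$. This is a local fact. Near a critical value, one sorts the terms by how many of the two colliding sheets lie in $\beta$, and applies the linear and quadratic loop equations.

The terms of $\mathcal Q$ that contain $\omega_{h,n+1}$ have all their other factors equal to $\omega_{0,1}$. At a point $z=(x,y)$ of $C_b$ they add up to $-\partial_yP_b\;\omega_{h,n+1}(z,\mathbf z)/dx$. Let $\mathcal U(z)$ be the sum of the remaining terms, which involve only differentials $\omega_{h',n'}$ with $2h'+n'<2h+n+1$. Then
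\[
\omega_{h,n+1}(z,\mathbf z)=(\mathcal U-\mathcal Q)\,\frac{dx}{\partial_yP_b},
\]
and $\mathcal Q\,dx/\partial_yP_b$ is holomorphic on $N$. A differential with no residues and no $\mathcal A$-periods is recovered from its polar parts by means of $H$. Hence
\begin{equation}\label{contour}
\omega_{h,n+1}(z_0,\mathbf z)=\sum_p\Res_{z\to p}H(z_0,z)\,\omega_{h,n+1}(z,\mathbf z)=\frac1{2\pi i}\oint_{\partial N}H(z_0,z)\,\mathcal U(z)\,\frac{dx}{\partial_yP_b}.
\end{equation}
On $\partial N$ the points of a fibre are distinct and $\partial_yP_b\ne0$. By induction, applied with smaller discs, the last integrand is holomorphic in $b$ near $b_0$. This proves the claim.

By \eqref{var}, $\partial_{\epsilon_j}F_h$ is holomorphic whenever $\mathcal B_j$ avoids $N$. This settles the smooth case. In the nodal case it only remains to study $\partial_{\epsilon_1}F_h$.

\medskip\noindent{\bf Step 2: There is a single polar term.}
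Let $R_h=\sum_p\Res_p\Phi\,\omega_{h,1}$. For $h\ge2$ this is $(2-2h)F_h$. For $h=1$, each ramification point contributes $-\frac1{24}$.

Each disc of $N$ contributes to $R_h$ the integral of $\frac1{2\pi i}\Phi\,\omega_{h,1}$ over its boundary, which is holomorphic by Step 1. Cut the annulus along $\mathcal B_1$. The function $\Phi$ jumps by $2\pi i\epsilon_1$ across the cut, so the annulus contributes
\[
\frac1{2\pi i}\oint\Phi\,\omega_{h,1}+\epsilon_1\int_{\mathcal B_1\cap N}\omega_{h,1},
\]
where the first integral is over its two boundary circles. On each circle the additive constant in $\Phi$ is irrelevant, because $\omega_{h,1}$ has no $\mathcal A_1$-period. So the first integral is holomorphic. The integral of $\omega_{h,1}$ over $\mathcal B_1\setminus N$ is holomorphic too. We conclude that
\[
R_h-\epsilon_1\partial_{\epsilon_1}F_h\quad\text{is holomorphic near }b_0 .
\]
Expanding in a Laurent series in $\epsilon_1$ gives, for all $h\ge1$,
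\[
\partial_{\epsilon_1}F_h=c_h\,\epsilon_1^{1-2h}+\text{holomorphic},
\]
with $c_h$ independent of $\epsilon_1$.

\medskip\noindent{\bf Step 3: The value of $c_h$.}
Near the node the curve has an equation
\[
(y-y_0(x))^2=\mu(x)\big((x-x_0)^2-4\kappa\big),
\]
where $\mu$ does not vanish and $\kappa/\epsilon_1$ has a non-zero limit as $\epsilon_1\to0$. Put $x-x_0=\sqrt\kappa\,(\zeta+\zeta^{-1})$, with $\mathcal A_1$ homologous to the positive unit circle. The local involution is $\iota(\zeta)=1/\zeta$. We call \emph{neck} a compact region of $\zeta\in\C^*$, and \emph{bulk} a fixed compact region away from the node. As $\epsilon_1\to0$, we have on the neck
\[
\frac{\omega_{0,1}-\iota^*\omega_{0,1}}{\epsilon_1}\to-(\zeta-\zeta^{-1})^2\frac{d\zeta}\zeta,\qquad
\omega_{0,2}\to\frac{d\zeta_1d\zeta_2}{(\zeta_1-\zeta_2)^2},\qquad 2\pi i\,\eta_1\to\frac{d\zeta}\zeta .
\]
Moreover, $\omega_{0,2}$ tends to zero if one argument is in the neck and the other in the bulk, and $\omega_{0,2}$ and $\eta_1$ have finite limits in the bulk \cite[Chapter III]{Fay}. The limits on the neck are the data of the Weber curve with $\epsilon=1$. Let $\omega^W_{h,n}$ be its differentials.

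The forms $\epsilon_1^{2h-2+n}\omega_{h,n}$ satisfy the recursion with $\omega_{0,1}$ replaced by $\omega_{0,1}/\epsilon_1$. Write the residues as integrals over fixed small circles. The recursion kernels at the ramification points of the bulk tend to zero. Those at $\zeta=\pm1$ tend to the Weber kernel if $z_0$ is in the neck, and to zero if $z_0$ is in the bulk. By induction, for $2h-2+n>0$, the form $\epsilon_1^{2h-2+n}\omega_{h,n}$ tends to $\omega^W_{h,n}$ if all its arguments are in the neck, and to zero if one of them is in the bulk.

The Riemann bilinear relations give
\[
\partial_{\epsilon_1}F_h=\oint_{\mathcal B_1}\omega_{h,1}=\sum_p\Res_{z\to p}\Big(2\pi i\int^z\eta_1\Big)\,\omega_{h,1}(z).
\]
Multiplying by $\epsilon_1^{2h-1}$ and passing to the limit, we obtain
\[
c_h=\sum_{\zeta=\pm1}\Res\ \log\zeta\ \omega^W_{h,1}=\partial_\epsilon F_h^W\big|_{\epsilon=1}.
\]
The Weber free energies are $F_1^W=-\frac1{12}\log\epsilon$ and $F_h^W=\frac{B_{2h}}{2h(2h-2)}\epsilon^{2-2h}$ for $h\ge2$ \cite{IKT}. Hence $c_h=-B_{2h}/2h$. \qed

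\end{document}
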